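# Continuous extension of traces of Sobolev maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the compact targets $\mathcal N$ for which the trace operator from $W^{1,p}(\mathbb B^m,\mathcal N)$ to $W^{1-1/p,p}(\mathbb S^{m-1},\mathcal N)$, with $1<p<m$, has a continuous right inverse, and those for which this inverse can also satisfy a linear estimate. Both properties are strictly stronger than surjectivity. When $\pi_j(\mathcal N)$ is nontrivial for some $2\le j\le p-2$, extensions cannot be chosen continuously, even if every boundary datum has one. The cause is a new, parametric obstruction, which we obtain from a min-max argument and Miller's theorem on the Sullivan conjecture.

## 1. Introduction

Let $\mathcal M$ be a compact Riemannian manifold of dimension $m$ with non-empty boundary and let $1<p<m$. We consider the energies
$$
\mathcal E^{1,p}(U)=\int_{\mathcal M}|DU|^p,\qquad 
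\mathcal E^{1-1/p,p}(u)=\int_{\partial\mathcal M}\int_{\partial\mathcal M}\frac{|u(x)-u(y)|^p}{d_{\partial \mathcal M}(x,y)^{m+p-2}}\,dx\,dy .
$$
By E. Gagliardo's theorem [9], the trace operator $\operatorname{tr}\colon W^{1,p}(\mathcal M,\mathbb R)\to W^{1-1/p,p}(\partial\mathcal M,\mathbb R)$ has a bounded linear right inverse. Thus an extension exists, depends continuously on the datum, and has a linearly controlled energy. In Banach spaces the first property implies the other two, with a possibly nonlinear inverse, by the Bartle–Graves theorem [1].

Let now $\mathcal N\subset\mathbb R^\nu$ be a compact connected Riemannian manifold without boundary. The spaces $W^{1,p}(\mathcal M,\mathcal N)$ and $W^{1-1/p,p}(\partial\mathcal M,\mathcal N)$ consist of the $\mathbb R^\nu$-valued Sobolev maps that take their values in $\mathcal N$ almost everywhere, and carry the norm topologies. An *extension operator* is a map
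$$
\operatorname{Ext}\colon W^{1-1/p,p}(\partial\mathcal M,\mathcal N)\to W^{1,p}(\mathcal M,\mathcal N)\qquad\text{such that}\qquad \operatorname{tr}\circ\operatorname{Ext}=\operatorname{id}.
$$
Throughout the paper, $\ell=\lfloor p\rfloor$.

An extension operator need not exist. A *topological obstruction* occurs when $\pi_{\ell-1}(\mathcal N)$ is nontrivial [4, 13]. An *analytical obstruction* occurs when one of the groups $\pi_1(\mathcal N),\dots,\pi_{\ell-1}(\mathcal N)$ is infinite [2, 4]. The individual maps that can be extended have been characterized by T. Isobe [14] and by K. Mazowiecka and J. Van Schaftingen [16].

On the ball $\mathbb B^m$, surjectivity of the trace has been proved under three successively weaker assumptions:

- **(A)** $\pi_1(\mathcal N),\dots,\pi_{\ell-1}(\mathcal N)$ are trivial (R. Hardt and F.-H. Lin [13]);
- **(B)** $\pi_1(\mathcal N)$ is finite and $\pi_2(\mathcal N),\dots,\pi_{\ell-1}(\mathcal N)$ are trivial (P. Mironescu and J. Van Schaftingen [19]);
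- **(C)** $\pi_1(\mathcal N),\dots,\pi_{\ell-2}(\mathcal N)$ are finite and $\pi_{\ell-1}(\mathcal N)$ is trivial (J. Van Schaftingen [22]).

When $\ell\le2$, we understand (B) and (C) to mean (A). The case (C) was conjectured in [4] and was still open in [16, 19]. Its solution settles the existence problem: the trace is surjective on $\mathbb B^m$ if and only if (C) holds [22, Theorem 1.1″].

These constructions rely on generic choices that depend on the datum. We ask which of the other properties of Gagliardo's extension survive for mappings. It turns out that the two earlier assumptions give the exact answers.

**Theorem 1.1.** *Let $1<p<m$ and $\mathcal M=\mathbb B^m$. There exists a continuous extension operator if and only if* (B) *holds.*

**Theorem 1.2.** *Let $1<p<m$ and $\mathcal M=\mathbb B^m$. The following statements are equivalent:*

1. *There is a continuous extension operator such that $\mathcal E^{1,p}(\operatorname{Ext}u)\le C\,\mathcal E^{1-1/p,p}(u)$.*
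2. *There is a continuous extension operator such that $\mathcal E^{1,p}(\operatorname{Ext}u)\le C\,(1+\mathcal E^{1-1/p,p}(u))$.*
3. *Condition* (A) *holds.*

In particular, for all the targets that [22] added to the previously known ones, extensions exist but no construction can produce them continuously. An example is $\mathcal N=\mathrm{SU}(3)/\mathrm{SO}(3)$ with $5\le p<6$, whose first four homotopy groups are $0,\mathbb Z/2,\mathbb Z/4,0$. For $\mathcal N=\mathbb{RP}^n$ and $3\le p<n+1$, continuous extension operators exist, but none satisfies a linear estimate.

The necessity in both theorems comes from a *parametric obstruction*, which cannot be detected on any single map. It persists when continuity is only required with respect to the $L^1$ distance between the extensions.

**Theorem 1.3.** *Let $1<p<m$. Assume that* (C) *holds and* (A) *fails, and let $j$ be the largest integer in $\{1,\dots,\ell-2\}$ for which $\pi_j(\mathcal N)$ is nontrivial.*

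**(a)** *If $j\ge2$, then for every $\mathcal M$ there is a compact set $\mathcal K\subset W^{1-1/p,p}(\partial\mathcal M,\mathcal N)$ with the following property. If $\operatorname{Ext}\colon\mathcal K\to W^{1,p}(\mathcal M,\mathcal N)$ is continuous into $L^1$ and $\operatorname{tr}\operatorname{Ext}u=u$ for all $u\in\mathcal K$, then*
$$\sup_{u\in\mathcal K}\mathcal E^{1,p}(\operatorname{Ext}u)=\infty .$$

**(b)** *If $j=1$ and $\mathcal M=\mathbb B^m$, then there is $c>0$ such that every extension operator that is continuous into $L^1$ satisfies, for all large $\Lambda$,*
$$
\sup\bigl\{\mathcal E^{1,p}(\operatorname{Ext}u):\mathcal E^{1-1/p,p}(u)\le\Lambda\bigr\}\ge c\,\Lambda^{\frac{p(m-1)}{m(p-1)}} .
$$

The exponent in (b) exceeds $1$ because $p<m$; we do not prove that it is optimal. Since (C) is necessary for surjectivity on every $\mathcal M$ [22], assertion (a) shows that (B) is necessary for a continuous extension operator on every $\mathcal M$. We do not study the further global conditions that may arise on domains other than the ball.

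The proof of Theorem 1.3 compares two growth rates. An element of finite order in $\pi_j(\mathcal N)$ yields families of boundary data with about $k$ parameters and energy at most $Ck^{(p-j)/(m-j)}$. Every continuous family of extensions must reach the energy $ck^{(p-j+1)/(m-j+1)}$, which is larger. When $j\ge2$ the data are constant outside a small ball, and a dilation makes the first energy tend to $0$ while the second tends to $\infty$.

Several ingredients have antecedents. The lower bound follows the Lusternik–Schnirelmann argument of M. Gromov [11] and L. Guth [12] for families of cycles, expressed through a cohomological index as in [8, 10]. Testing an extension on discs that link the support of the datum, and concentrating bad examples at small scales, are ideas from the analytical obstruction [2, 19, 20]. Restriction to generic simplices goes back to B. White [23]. The finite dimension of $\mathcal N$ enters through theorems of H. Miller [17] and of J. Lannes and L. Schwartz [15].

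Theorem 1.3 is proved in Section 2. In Section 3 we construct the continuous operators and prove Theorems 1.1 and 1.2. We write $\Pi$ for the nearest-point retraction of a neighborhood of $\mathcal N$ onto $\mathcal N$.

## 2. The parametric obstruction

In this section $j$ is as in Theorem 1.3. We set
$$
d=j-1,\qquad a=m-j,\qquad h=\ell-d,
$$
and we fix $q$ with $p-1<q<\ell$. Then
$$
3\le h\le a,\qquad a+d=m-1,\qquad d+2\le p-1<q<h+d. \tag{2.1}
$$

We fix $b\in\mathcal N$ and a subgroup $G$ of prime order $r$ of the finite group $\pi_j(\mathcal N,b)$. We identify $G$ with the $r$-th roots of unity and define
$$
\mathcal C=\{tg:t\ge0,\ g\in G\}\subset\mathbb C,\qquad E_k=\{z\in\mathcal C^k:|z_1|+\dots+|z_k|=1\}.
$$
The set $E_k$ is the join of $k$ copies of $G$. It is a $(k-2)$-connected complex of dimension $k-1$ on which $G$ acts freely.

**Proposition 2.1.** *There are $C,c>0$ and $k_0\in\mathbb N$ with the following property. Let $k\ge k_0$ and $\tau\in(0,1]$; if $j=1$, assume that $\tau=1$ and $\mathcal M=\mathbb B^m$. Then there is a continuous map $z\mapsto u_z$ from $E_k$ to $W^{1-1/p,p}(\partial\mathcal M,\mathcal N)$ such that $u_{gz}=u_z$ for $g\in G$ and:*

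**(i)** *For every $z$,*
$$\mathcal E^{1-1/p,p}(u_z)\le C\tau^{m-p}k^{\frac{p-j}{m-j}},$$
*and $u_z=b$ outside a set of measure at most $C\tau^{m-1}$.*

**(ii)** *If $U_z\in W^{1,p}(\mathcal M,\mathcal N)$ depends continuously on $z$ in $L^1$, $\operatorname{tr}U_z=u_z$ and $U_{gz}=U_z$, then*
$$\sup_{z\in E_k}\mathcal E^{1,p}(U_z)\ge c\,\tau^{m-p}k^{\frac{p-j+1}{m-j+1}} .$$

Unless stated otherwise, the constants in this section are independent of $k$, $\tau$ and $z$.

### 2.1. A Borsuk–Ulam theorem for loop spaces

Consider the continuous maps $\gamma\colon\mathbb R^d\to\mathcal N$ such that $\gamma(y)=b$ for $|y|\ge2$, with the uniform distance. Let $\mathcal L$ be the path component of the constant map $b$. When $d=0$, this means $\mathcal L=\mathcal N$. We have $\pi_i(\mathcal L)\simeq\pi_{i+d}(\mathcal N)$ for $i\ge1$.

For a small fixed $\delta>0$, the paths $t\mapsto\Pi((1-t)\gamma+t\gamma')$ contract each ball $B(\gamma,\delta)$ to its center. Hence $\mathcal L$ contains these balls when $\gamma\in\mathcal L$, and it has a universal covering $\widetilde{\mathcal L}$ by which they are evenly covered. The group $G\subset\pi_1(\mathcal L)$ acts on $\widetilde{\mathcal L}$ by deck transformations.

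If $\tilde\gamma$ lies above $\gamma$, we denote by $\mathcal V(\tilde\gamma)$ the sheet above $B(\gamma,\delta)$ obtained by lifting these paths from $\tilde\gamma$. By continuity of path lifting, the relation $\tilde\gamma'\in\mathcal V(\tilde\gamma)$ is open in $\widetilde{\mathcal L}\times\widetilde{\mathcal L}$.

We use two results from homotopy theory, in which $\operatorname{Map}_*$ denotes the space of pointed maps and $BG$ the classifying space of $G$.

- *Miller's theorem* [17]. If $X$ is a finite-dimensional CW complex, then $\operatorname{Map}_*(BG,X)$ is weakly contractible.
- *The Lannes–Schwartz theorem* [15] (see also [21, Chapter 8]). Let $Y$ be a connected nilpotent space with finite fundamental group, such that $H^*(Y;\mathbb F_r)$ is finite-dimensional in each degree. If $\operatorname{Map}_*(BG,Y)$ is weakly contractible, then every element of $H^*(Y;\mathbb F_r)$ lies in a finite-dimensional subspace invariant under the Steenrod operations.

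**Lemma 2.2.** *There is an integer $e\ge1$, independent of $k$, with the following property. If $E_k$ is the union of $n$ closed $G$-invariant sets, each admitting a continuous equivariant map into $\widetilde{\mathcal L}$, then $2en\ge k$.*

*Proof.* We use Čech cohomology with coefficients in $\mathbb F_r$. A generator $w$ of $H^2(BG)$ is not nilpotent. It defines a class, still denoted by $w$, on the base of any principal $G$-bundle, naturally with respect to equivariant maps.

We claim that $w^e=0$ on $Y=\widetilde{\mathcal L}/G$ for some $e$. If $d=0$, this holds because $Y$ is a finite-dimensional manifold.

If $d\ge1$, then $Y$ is a connected covering of a component of the $d$-fold loop space of $\mathcal N$. It is therefore an $H$-space, and in particular nilpotent, and $\pi_1(Y)=G$. The homotopy groups of $\mathcal N$ are finitely generated because its universal covering is compact, so $Y$ has finite type. The space $\operatorname{Map}_*(BG,\mathcal L)$ is the $d$-fold loop space of $\operatorname{Map}_*(BG,\mathcal N)$, and is weakly contractible by Miller's theorem. So is $\operatorname{Map}_*(BG,Y)$, which is a non-empty union of its components.

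The classes $w^{r^i}$ are obtained from $w$ by Steenrod operations. By the Lannes–Schwartz theorem they span a finite-dimensional space. Since their degrees are distinct, one of them vanishes, which proves the claim.

It follows that $w^e$ vanishes on the quotient of each of the $n$ closed sets. By continuity of Čech cohomology, it vanishes on an open neighborhood of each quotient in $E_k/G$. Hence $w^{en}=0$ on $E_k/G$. Since $E_k$ is $(k-2)$-connected, the map $H^i(BG)\to H^i(E_k/G)$ is injective for $i\le k-1$. Therefore $2en\ge k$. ∎

The maximality of $j$ is used in the next lemma.

**Lemma 2.3.** *There is a Lipschitz map $\phi\colon E_h\times\mathbb R^d\to\mathcal N$ such that $\phi(g\zeta,y)=\phi(\zeta,y)$ for $g\in G$ and $\phi(\zeta,y)=b$ for $|y|\ge1$. Moreover, there is a continuous equivariant map $\tilde\phi\colon E_h\times(0,1]\to\widetilde{\mathcal L}$ such that $\tilde\phi(\zeta,\varrho)$ lies above $y\mapsto\phi(\zeta,y/\varrho)$.*

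*Proof.* If $2\le i\le h-2$, then $j<i+d\le\ell-2$, and so $\pi_i(\widetilde{\mathcal L})$ is trivial. Thus $\widetilde{\mathcal L}$ is $(h-2)$-connected. Since $E_h$ is a free $G$-complex of dimension $h-1$, we can construct an equivariant map $E_h\to\widetilde{\mathcal L}$, one orbit of cells at a time.

Its projection is a continuous $G$-invariant map $E_h\times\mathbb R^d\to\mathcal N$. After a dilation in $y$, it equals $b$ for $|y|\ge1/2$. We approximate it uniformly by an $\mathbb R^\nu$-valued Lipschitz map equal to $b$ for $|y|\ge1$, average over $G$, and compose with $\Pi$. This gives $\phi$. These modifications and the dilations by $\varrho$ are $G$-invariant homotopies, and they lift equivariantly. ∎

### 2.2. From the Hilbert curve to sweepouts

**Lemma 2.4.** *For every $k$ there is a continuous map $(z,x)\mapsto f_z(x)$ from $E_k\times\overline{\mathbb B}{}^a$ to $\mathcal C^h$ such that $f_{gz}=gf_z$ and each $f_z$ is $C$-Lipschitz. The function $\varrho_z=|f_z^1|+\dots+|f_z^h|$ satisfies $\varrho_z\le1$ and*
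$$
\int_{\mathbb B^a}\varrho_z^{-s}\le C_s\,k^{s/a}\qquad\text{for }0<s<h. \tag{2.2}
$$

*Proof.* Let $\mathfrak h\colon[0,1]\to[0,1]^a$ be the Hilbert curve [7]. It is continuous, and $\mathfrak h(0)$ and $\mathfrak h(1)$ are vertices of the cube. For each $n$, it maps the $2^{an}$ consecutive closed intervals of length $2^{-an}$ onto the $2^{an}$ closed dyadic cubes of side $2^{-n}$. We call these the cubes of generation $n$.

For $z\in E_k$, let $T_0=0$ and $T_l=|z_1|+\dots+|z_l|$. For $x\in[0,1]^a$, define
$$
F_z(x)=\sum_{l\,:\,z_l\ne0}\frac{z_l}{|z_l|}\,\operatorname{dist}\bigl(x,\mathfrak h([0,T_{l-1}]\cup[T_l,1])\bigr).
$$
If the $l$-th distance is positive, then $\mathfrak h^{-1}(x)\subset(T_{l-1},T_l)$. Hence at most one term is nonzero, and $F_z$ is a $1$-Lipschitz map into $\mathcal C$. The $l$-th distance is continuous in $(z,x)$ and vanishes identically when $z_l=0$. So $F$ is continuous, and clearly $F_{gz}=gF_z$.

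Call a dyadic cube *pure* if the corresponding interval contains no $T_l$ in its interior. The subcubes of a pure cube are pure, and each generation contains at most $k$ cubes that are not pure. The maximal pure cubes therefore cover almost all of $[0,1]^a$, and at most $\min(2^{an},2^ak)$ of them have generation $n$.

Let $\Gamma_n$ be the union of the hyperplanes $\{x_i\in2^{-n}\mathbb Z\}$. If $Q$ is a pure cube of generation at most $n$, then
$$
|F_z(x)|\ge\operatorname{dist}(x,\partial Q)\ge\operatorname{dist}(x,\Gamma_n)\qquad\text{for }x\in Q. \tag{2.3}
$$

Since $h\le a$, we can choose invertible affine maps $R_1,\dots,R_h$ that send $\overline{\mathbb B}{}^a$ into $[0,1]^a$ and are in general position: whenever one coordinate of each $R_i$ is selected, the $h$ linear parts are independent. We set
$$
f_z(x)=\frac1{h\sqrt a}\bigl(F_z(R_1x),\dots,F_z(R_hx)\bigr).
$$
Only (2.2) remains to be checked.

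For almost every $x$, each point $R_ix$ lies in a maximal pure cube. Let $n$ be the largest of the $h$ generations, attained at the index $i_0$ by a cube $Q$. Then $x\in R_{i_0}^{-1}Q$ and, by (2.3),
$$
\varrho_z(x)\ge c\sum_{i=1}^h\operatorname{dist}(R_ix,\Gamma_n).
$$
The set $R_{i_0}^{-1}Q$ has diameter at most $C2^{-n}$, so only a bounded number of hyperplanes of $\Gamma_n$ are relevant on it. By general position, the last sum dominates there a multiple of the distance to a union of boundedly many affine subspaces of codimension $h$. Since $s<h$, the integral of its power $-s$ over $R_{i_0}^{-1}Q$ is at most $C_s2^{n(s-a)}$. Summing over $i_0$ and $Q$, and using $0<s<a$, we get
$$
\int_{\mathbb B^a}\varrho_z^{-s}\le C_s\sum_{n\ge0}\min(2^{an},2^ak)\,2^{n(s-a)}\le C_s\,k^{s/a}.\qquad∎
$$

### 2.3. From sweepouts to boundary data

*Proof of Proposition 2.1 (i).* By (2.2), $\varrho_z>0$ almost everywhere. For $x\in\mathbb B^a$ with $\varrho_z(x)>0$ and $y\in\mathbb R^d$, we define
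$$
v_z(x,y)=\phi\Bigl(\frac{f_z(x)}{\varrho_z(x)},\frac{y}{\varrho_z(x)}\Bigr).
$$
Then $v_{gz}=v_z$, $v_z=b$ where $|y|\ge\varrho_z(x)$, and $|Dv_z|\le C/\varrho_z$. The maps $\min(1,\varrho_z/\varepsilon)(v_z-b)$ are Lipschitz, satisfy the same gradient bound, and vanish on the same set. Letting $\varepsilon\to0$ and using (2.1) and (2.2), we see that $v_z$ is weakly differentiable and
$$
\int_{\mathbb B^a\times\mathbb R^d}|Dv_z|^s\le C\int_{\mathbb B^a}\varrho_z^{\,d-s}\le Ck^{(s-d)/a}\qquad\text{for }s\in\{p-1,q\}. \tag{2.4}
$$

Let $\psi\colon\mathbb S^a\to\overline{\mathbb B}{}^a$ be given by $\psi(\omega_0,\omega')=\omega'/(1+|\omega_0|)$. It is bi-Lipschitz from each closed hemisphere onto the ball. We choose an embedding
$$
\Theta\colon\mathbb S^a\times\overline{\mathbb B}{}^d_2\times[0,1]\to\mathcal M
$$
that multiplies distances by factors between $\tau/C$ and $C\tau$, and such that $\Theta(\omega,y,t)\in\partial\mathcal M$ if and only if $t=0$. If $d=0$, we take the collar $\Theta(\omega,t)=(1-t/2)\omega$ of the ball. If $d\ge1$, we take the product of $[0,1]$ with a tubular neighborhood of a sphere $\mathbb S^a\subset\mathbb R^{m-1}$, dilate it, and transport it by a boundary chart. We define
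$$
u_z(\Theta(\omega,y,0))=v_z(\psi(\omega),y),
$$
and $u_z=b$ on the rest of $\partial\mathcal M$.

Since $p-1>1$ and $u_z$ is bounded, the Gagliardo–Nirenberg inequality [6] and (2.4) give
$$
\mathcal E^{1-1/p,p}(u_z)\le C\int_{\partial\mathcal M}|Du_z|^{p-1}\le C\tau^{m-p}k^{\frac{p-j}{m-j}} .
$$
If $z_n\to z$, then $u_{z_n}\to u_z$ almost everywhere, and the sequence is bounded in $W^{1,q}\cap L^\infty$. The Gagliardo–Nirenberg inequality
$$
\|u\|_{W^{1-1/p,p}}\le C\|u\|_{W^{1,q}}^{1-1/p}\|u\|_{L^s}^{1/p},\qquad s=\frac q{q-p+1}<\infty,
$$
applied to $u_{z_n}-u_z$, shows that $z\mapsto u_z$ is continuous. ∎

### 2.4. From extensions to liftings

Let $(U_z)$ be as in Proposition 2.1 (ii). We may assume that its energies are bounded. We first change variables, so as to view $U_z$ as a map into $\mathcal L$.

The cylinder $\overline{\mathbb B}{}^d\times[0,1]$ is the cone with apex $(0,1)$ over the union of its bottom and its lateral side. We set
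$$
\Xi(y,0)=(y,0),\qquad \Xi(y,t)=((1+t)y,0)\quad\text{if }|y|=1,\qquad \Xi(0,1)=(0,1),
$$
and extend $\Xi$ affinely along the segments issuing from the apex. Then $\Xi$ is a bi-Lipschitz map from the cylinder onto the cone with the same apex and base $\overline{\mathbb B}{}^d_2\times\{0\}$. If $d=0$, it is the identity of $[0,1]$.

Let $\Omega=\mathbb B^a\times(-1,1)$, and let $\Omega_+$ and $\Omega_-$ be its parts where the last coordinate is positive and negative. Let $\psi_+^{-1}$ invert $\psi$ on the upper hemisphere. For $\xi=(x,t)\in\Omega$ and $y\in\mathbb R^d$, we define
$$
W_z(\xi,y)=\begin{cases}
U_z\bigl(\Theta(\psi_+^{-1}(x),\Xi(y,t))\bigr)&\text{if }t>0\text{ and }|y|<1,\\
v_z(x,y)&\text{if }t<0\text{ and }|y|<1,\\
b&\text{if }|y|\ge1.
\end{cases}
$$
The traces agree on the interfaces, because $\operatorname{tr}U_z=u_z$ and $v_z=b$ for $|y|\ge1$. Thus the maps $W_z$ form a bounded family in $W^{1,q}(\Omega\times\mathbb B_2^d)$, with a bound that may depend on $k$ and $\tau$. This family is continuous in $L^q$, satisfies $W_{gz}=W_z$, and
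$$
\int_{\Omega_+\times\mathbb R^d}|DW_z|^p\le C\tau^{p-m}\,\mathcal E^{1,p}(U_z). \tag{2.5}
$$

We will restrict these maps to generic segments and triangles. We denote by $\Delta^i$ the standard $i$-simplex.

**Lemma 2.5.** *Let $O\subset\mathbb R^{a+1}$ be bounded, open and convex, let $B\subset\mathbb R^d$ be a ball, and let $s\in\{q,p\}$ and $i\in\{0,1,2\}$. If $W\in W^{1,s}(O\times B)$, then for almost every $\boldsymbol\xi=(\xi_0,\dots,\xi_i)\in O^{i+1}$ the map*
$$
W_{\boldsymbol\xi}(\lambda,y)=W(\lambda_0\xi_0+\dots+\lambda_i\xi_i,\,y)
$$
*has a continuous representative on $\Delta^i\times\overline B$. For almost every $\boldsymbol\xi$, these representatives are compatible with restriction to faces. For every $\eta>0$,*
$$
\int_{O^{i+1}}\sup|W_{\boldsymbol\xi}|^s\,d\boldsymbol\xi\le\eta\|DW\|_{L^s}^s+C_\eta\|W\|_{L^s}^s. \tag{2.6}
$$

*Proof.* For each $\lambda\in\Delta^i$, some $\lambda_l$ is at least $1/3$. Integrating first in $\xi_l$, we obtain for every measurable $F\ge0$
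$$
\int_{O^{i+1}}F(\lambda_0\xi_0+\dots+\lambda_i\xi_i)\,d\boldsymbol\xi\le C\int_OF. \tag{2.7}
$$
Since $i+d<s$ by (2.1), the space $W^{1,s}(\Delta^i\times B)$ embeds compactly into the continuous functions. The associated interpolation inequality and (2.7) give (2.6) when $W$ is smooth. All the assertions then follow by approximation. ∎

In particular, for almost every pair $(\xi,\xi')\in\Omega^2$, the formula
$$
\gamma^z_{\xi,\xi'}(\lambda)=W_z((1-\lambda)\xi+\lambda\xi',\cdot),\qquad\lambda\in[0,1],
$$
defines a continuous path of continuous maps from $\mathbb R^d$ to $\mathcal N$.

**Lemma 2.6.** *There are measurable maps $\widetilde W_z\colon\Omega\to\widetilde{\mathcal L}$, for $z\in E_k$, such that:*

**(a)** *for almost every $(\xi,\xi')$, the path $\gamma^z_{\xi,\xi'}$ lies in $\mathcal L$ and lifts to a path from $\widetilde W_z(\xi)$ to $\widetilde W_z(\xi')$;*

**(b)** *$\widetilde W_{gz}=g\widetilde W_z$ almost everywhere;*

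**(c)** *if $z_n\to z$, then a subsequence of $\widetilde W_{z_n}$ converges almost everywhere to $\widetilde W_z$.*

*Proof.* For $\xi=(x,t)\in\Omega_-$ with $\varrho_z(x)>0$, we set
$$
\tilde v_z(\xi)=\tilde\phi\bigl(f_z(x)/\varrho_z(x),\varrho_z(x)\bigr).
$$
This point lies above $W_z(\xi,\cdot)$. It is continuous in $(z,\xi)$ and equivariant in $z$.

By (2.2) with $s=2<h$ and by (2.7), the function $\varrho_z^{-2}$ is integrable along almost every segment. As $\varrho_z$ is Lipschitz, it has no zero on such a segment. Hence $\tilde v_z$ lifts $\gamma^z_{\xi',\xi''}$ for almost every $(\xi',\xi'')\in\Omega_-^2$.

For almost every $(\xi',\xi)\in\Omega_-\times\Omega$, the path $\gamma^z_{\xi',\xi}$ starts in $\mathcal L$ and thus stays in $\mathcal L$. Let $S_z(\xi',\xi)$ be the endpoint of its lift starting at $\tilde v_z(\xi')$. This is a measurable function of $(\xi',\xi)$.

By Lemma 2.5, almost every triangle with vertices $\xi',\xi''\in\Omega_-$ and $\xi\in\Omega$ is mapped continuously into $\mathcal L$. Lifting this triangle gives $S_z(\xi',\xi)=S_z(\xi'',\xi)$. So, for almost every $\xi$, the function $S_z(\cdot,\xi)$ is almost everywhere equal to a constant, which we call $\widetilde W_z(\xi)$.

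Lifting the triangles with one vertex in $\Omega_-$ and two in $\Omega$ gives (a). Assertion (b) follows from $W_{gz}=W_z$ and $\tilde v_{gz}=g\tilde v_z$.

For (c), we apply (2.6) with $s=q$ to $W_{z_n}-W_z$, and let $n\to\infty$ and then $\eta\to0$. Along a subsequence, $\gamma^{z_n}_{\xi',\xi}$ converges uniformly to $\gamma^z_{\xi',\xi}$ for almost every pair. Since $\tilde v_{z_n}(\xi')\to\tilde v_z(\xi')$, continuity of path lifting gives $S_{z_n}\to S_z$ almost everywhere. ∎

### 2.5. From liftings to the energy bound

**Lemma 2.7.** *There is $\varepsilon>0$ such that, for every cube $Q\subset\Omega_+$ of side $\kappa$, the set*
$$
Z_Q=\Bigl\{z\in E_k:\int_{Q\times\mathbb R^d}|DW_z|^p\le\varepsilon\kappa^{m-p}\Bigr\}
$$
*is closed and $G$-invariant, and admits a continuous equivariant map into $\widetilde{\mathcal L}$.*

*Proof.* The set $Z_Q$ is invariant, and it is closed by lower semicontinuity. Let $\overline W_z(y)$ be the average of $W_z$ over $Q\times B_\kappa(y)$. This function is continuous in $(z,y)$ and equals $b$ for $|y|\ge2$, since $\kappa\le1$. We claim that
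$$
\frac1{|Q|^2}\int_Q\int_Q\sup_{\lambda,y}\bigl|\gamma^z_{\xi,\xi'}(\lambda)(y)-\overline W_z(y)\bigr|^p\,d\xi\,d\xi'\le C\kappa^{p-m}\int_{Q\times\mathbb R^d}|DW_z|^p. \tag{2.8}
$$
By scaling, we may take $\kappa=1$. Cover $\mathbb R^d$ by balls $B_1(y_n)$ whose doubles have bounded overlap, and let $c_n$ be the average of $W_z$ over $Q\times B_2(y_n)$. By (2.6) and the Poincaré inequality, the energy on $Q\times B_2(y_n)$ controls the left-hand side of (2.8) with $c_n$ in place of $\overline W_z$ and with $y$ restricted to $B_1(y_n)$. It also controls $|\overline W_z(y)-c_n|^p$ for these $y$. Summing over $n$ proves the claim.

Choose $\varepsilon$ so small that, for $z\in Z_Q$, the supremum in (2.8) is less than $(\delta/2)^p$ for a proportion at least $3/4$ of the pairs $(\xi,\xi')$. Then $\alpha_z=\Pi\circ\overline W_z$ is well defined and continuous in $z\in Z_Q$. For these pairs, the path $\gamma^z_{\xi,\xi'}$ lies in $B(\alpha_z,\delta)$. By Lemma 2.6 (a), $\alpha_z$ belongs to $\mathcal L$, and $\widetilde W_z(\xi)$ and $\widetilde W_z(\xi')$ lie in the same sheet above this ball.

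Let $\mu_i$ be the proportion of $Q$ that $\widetilde W_z$ sends into the $i$-th sheet. We have $\sum\mu_i\le1$ and $\sum\mu_i^2\ge3/4$, so some $\mu_i$ is at least $3/4$. Hence there is exactly one point $\tilde\alpha_z$ above $\alpha_z$ such that $\widetilde W_z\in\mathcal V(\tilde\alpha_z)$ on more than half of $Q$. By Lemma 2.6 (b), $\tilde\alpha_{gz}=g\tilde\alpha_z$.

To prove continuity, let $z_n\to z$ in $Z_Q$ and choose points $\tilde\beta_n$ above $\alpha_{z_n}$ that converge to $\tilde\alpha_z$. The sheet relation is open. By Lemma 2.6 (c) and Fatou's lemma, every subsequence has a further subsequence along which $\widetilde W_{z_n}\in\mathcal V(\tilde\beta_n)$ on more than half of $Q$. For such indices $\tilde\beta_n=\tilde\alpha_{z_n}$. Therefore $\tilde\alpha_{z_n}\to\tilde\alpha_z$. ∎

*Proof of Proposition 2.1 (ii).* Let $k\ge k_0=2e+1$ and $n=\lfloor(k-1)/(2e)\rfloor$. The set $\Omega_+$ has dimension $a+1=m-j+1$, and so contains $n$ disjoint cubes of side $\kappa=c\,n^{-1/(m-j+1)}$.

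Since $2en<k$, Lemmas 2.2 and 2.7 show that the corresponding sets $Z_Q$ do not cover $E_k$. For a point $z$ outside all of them,
$$
\int_{\Omega_+\times\mathbb R^d}|DW_z|^p\ge n\varepsilon\kappa^{m-p}\ge c\,k^{\frac{p-j+1}{m-j+1}} .
$$
We conclude by (2.5). ∎

*Proof of Theorem 1.3.* Let $\alpha=\frac{p-j}{m-j}$ and $\beta=\frac{p-j+1}{m-j+1}$. Since $p<m$, we have $0<\alpha<\beta$.

For (a), we apply Proposition 2.1 for each $k\ge k_0$, with $\tau^{m-p}=k^{-(\alpha+\beta)/2}$. Let $\mathcal K_k$ be the resulting compact set of boundary data. By (i),
$$\sup_{u\in\mathcal K_k}\|u-b\|_{W^{1-1/p,p}}\to0\qquad\text{as }k\to\infty,$$
so the set $\mathcal K=\{b\}\cup\bigcup_k\mathcal K_k$ is compact. If $\operatorname{Ext}$ is as in the statement, the maps $U_z=\operatorname{Ext}u_z$ satisfy the assumptions of (ii). Hence
$$
\sup_{u\in\mathcal K_k}\mathcal E^{1,p}(\operatorname{Ext}u)\ge c\,k^{(\beta-\alpha)/2}\to\infty .
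$$

For (b), we take $\tau=1$ and the largest $k$ such that $Ck^\alpha\le\Lambda$, where $C$ is the constant in (i). Then (ii) gives the lower bound $c\Lambda^{\beta/\alpha}$, and $\beta/\alpha=\frac{p(m-1)}{m(p-1)}$. ∎

## 3. Construction of continuous extension operators

In this section $\mathcal M=\mathbb B^m$ and $d_0(x)=1-|x|$.

### 3.1. Highly connected targets

**Proposition 3.1.** *If* (A) *holds, there is a continuous extension operator such that $\mathcal E^{1,p}(\operatorname{Ext}u)\le C\,\mathcal E^{1-1/p,p}(u)$.*

We follow the projection method of Hardt and Lin. Their argument translates the linear extension by a generic vector that depends on $u$. We replace this vector by one oscillating function that works for all $u$.

**Lemma 3.2.** *Let $X\subset\mathbb R^\nu$ be contained in finitely many affine planes of codimension $\ell+1$, and let $\delta,C_0>0$. There is a locally Lipschitz map $\omega\colon\mathbb B^m\to\mathbb R^\nu$, with $|\omega|\le\delta$ and $|D\omega|\le C/d_0$, that has the following property. If $B$ is a ball with center $x_0$ and radius at most $d_0(x_0)/2$, and $V\in C^1(B,\mathbb R^\nu)$ satisfies $|DV|\le C_0/d_0$, then*
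$$
\int_B\operatorname{dist}(V+\omega,X)^{-s}\le C_s\,d_0(x_0)^m\qquad\text{for }0<s<\ell+1 .
$$

*Proof.* For each of the planes $A$, let $P_A$ be the orthogonal projection onto its normal space. Choose a linear map $L\colon\mathbb R^{\ell+1}\to\mathbb R^\nu$ such that every $P_AL$ is invertible and $|L\zeta|\le\delta$ for $\zeta\in[-1,1]^{\ell+1}$.

Note that $\ell+1\le m$. For a large number $K$, we define $\omega=L(\omega_1,\dots,\omega_{\ell+1})$, where
$$
\omega_i(x)=\max_{n\in\mathbb Z}\Bigl(\operatorname{dist}(K2^nx_i,\mathbb Z)-\bigl|n+\log_2d_0(x)\bigr|\Bigr).
$$
We have $|\omega_i|\le1/2$, and any maximizing $n$ satisfies $1/2\le2^nd_0(x)\le2$. This gives the bounds on $\omega$ and $D\omega$.

Let $t_0=d_0(x_0)$. At each point of $B$, the map $P_A(V+\omega)$ coincides with one of at most $C(K)$ maps of the form
$$
x\mapsto P_AL\bigl(\pm K2^{n_1}x_1,\dots,\pm K2^{n_{\ell+1}}x_{\ell+1}\bigr)+\Phi(x).
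$$
Here $1/3\le2^{n_i}t_0\le4$, and $\Phi$ is $C_1/t_0$-Lipschitz on $B$ with $C_1$ independent of $K$.

Fix $K$ so large that each of these maps multiplies distances by at least $1/t_0$ when $x_{\ell+2},\dots,x_m$ are held fixed. By Fubini's theorem,
$$
|\{x\in B:\operatorname{dist}(V(x)+\omega(x),A)<t\}|\le C\,t^{\ell+1}t_0^m\qquad\text{for all }t>0 .
$$
The conclusion follows by integrating in $t$ and summing over the planes. ∎

*Proof of Proposition 3.1.* We may assume that $\nu\ge\ell+1$. Fix a cube $\mathcal Q\subset\mathbb R^\nu$ whose interior contains the closed unit neighborhood of the convex hull of $\mathcal N$.

By (A) and [13, Lemma 6.1] (see [5, Lemma 2.2]), there are a closed set $X\subset\mathcal Q\setminus\mathcal N$, contained in finitely many planes of codimension $\ell+1$, and a locally Lipschitz retraction $P\colon\mathcal Q\setminus X\to\mathcal N$ with
$$|DP|\le C/\operatorname{dist}(\cdot,X).$$
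We mollify $P$ at a scale that is a small multiple of the distance to $X\cup\partial\mathcal Q$, interpolate with $\Pi$ near $\mathcal N$, and project back. We may thus assume that $P$ is smooth in the interior of $\mathcal Q\setminus X$ and equals $\Pi$ near $\mathcal N$.

Choose $\delta\in(0,1)$ such that $\operatorname{dist}(X,\mathcal N)\ge4\delta$ and $P=\Pi$ on the $2\delta$-neighborhood of $\mathcal N$. Let $\chi\colon\mathbb R^\nu\to[0,1]$ be smooth, equal to $0$ near $\mathcal N$, and equal to $1$ where $\operatorname{dist}(\cdot,\mathcal N)\ge\delta$.

Let $V$ be the harmonic extension of $u$. It takes its values in the convex hull of $\mathcal N$ and depends continuously on $u$ in $W^{1,p}$. It satisfies $\mathcal E^{1,p}(V)\le C\mathcal E^{1-1/p,p}(u)$ and $|DV|\le C_0/d_0$, with $C_0$ independent of $u$. With $\omega$ given by Lemma 3.2, we define
$$
\operatorname{Ext}u=U=P\circ Y,\qquad Y=V+\chi(V)\,\omega .
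$$

**Step 1. The energy estimate.** Cover $\mathbb B^m$ by a locally finite family of balls $B=B(x_B,\theta d_0(x_B))$ with bounded overlap. We take $\theta\le1/2$ so small that $V$ oscillates by at most $\delta$ on each ball, whatever $u$ is. We have $|DY|\le C(|DV|+\chi(V)/d_0)$.

If $\operatorname{dist}(V,\mathcal N)\le2\delta$ throughout $B$, then $\operatorname{dist}(Y,X)\ge\delta$ on $B$, and so $|DU|\le C|DY|$. Otherwise $\chi(V)=1$ on $B$ and $Y=V+\omega$, so Lemma 3.2 applies. In this case $U$ is weakly differentiable, as is seen by letting $\varepsilon\to0$ in $\min(1,\operatorname{dist}(Y,X)/\varepsilon)\,U$. In both cases,
$$
\int_B|DU|^s\le C_s\int_B\Bigl(|DV|^s+\frac{\chi(V)^s}{d_0^s}\Bigr)\qquad\text{for }1\le s<\ell+1. \tag{3.1}
$$
The function $\chi(V)$ has zero trace. We sum (3.1) with $s=p$ and apply Hardy's inequality to obtain $\mathcal E^{1,p}(U)\le C\mathcal E^{1,p}(V)$.

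Moreover, $|U-V|\le C\operatorname{dist}(V,\mathcal N)$. Hardy's inequality gives $(U-V)/d_0\in L^p$, and hence $\operatorname{tr}U=u$.

**Step 2. Continuity.** Let $u_n\to u$, and let $V_n$ and $U_n$ be the corresponding maps. Then $V_n\to V$ in $W^{1,p}$ and in $C^1_{\mathrm{loc}}$. Since $Y\notin X$ almost everywhere, $U_n\to U$ and $DU_n\to DU$ almost everywhere. By (3.1) with some $s\in(p,\ell+1)$, the convergence holds in $W^{1,p}_{\mathrm{loc}}$.

Furthermore, $\chi(V_n)\to\chi(V)$ in $W^{1,p}_0$, so $\chi(V_n)/d_0$ converges in $L^p$. Summing (3.1) with $s=p$ over the balls near the boundary shows that the energy of $U_n$ there is small, uniformly in $n$. Thus $U_n\to U$ in $W^{1,p}$. ∎

### 3.2. Targets with finite fundamental group

**Proposition 3.3.** *If* (B) *holds, there is a continuous extension operator.*

We construct operators locally by lifting to the universal covering, as in [19], and then glue them with the next lemma.

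**Lemma 3.4.** *For $\sigma\in[0,1]$ and maps $U,U'\in W^{1,p}(\mathbb B^m,\mathcal N)$ with the same trace, one can define a map $U\star_\sigma U'\in W^{1,p}(\mathbb B^m,\mathcal N)$ with that trace, continuously in $(\sigma,U,U')$, such that $U\star_0U'=U$ and $U\star_1U'=U'$.*

*Proof.* For $\sigma>0$, we set
$$
(U\star_\sigma U')(x)=\begin{cases}
U(x)&\text{if }|x|\ge\sigma,\\
U(\sigma^2x/|x|^2)&\text{if }\sigma^2\le|x|<\sigma,\\
U'(x/\sigma^2)&\text{if }|x|<\sigma^2.
\end{cases}
$$
The traces agree on the two spheres, and a change of variables gives
$$
\int_{|x|<\sigma}|D(U\star_\sigma U')|^p=\int_{\sigma<|x|<1}\Bigl(\frac{\sigma}{|x|}\Bigr)^{2(m-p)}|DU|^p+\sigma^{2(m-p)}\int_{\mathbb B^m}|DU'|^p .
$$
On pairs of $\mathbb R^\nu$-valued maps with the same trace, $\star_\sigma$ is thus a linear operator, bounded uniformly in $\sigma$. For a fixed pair, it is continuous in $\sigma\in(0,1]$ by continuity of dilations in $L^p$. As $\sigma\to0$ the right-hand side tends to $0$, because $p<m$, and so $U\star_\sigma U'\to U$. ∎

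*Proof of Proposition 3.3.* By Proposition 3.1 we may assume that $\ell\ge3$. The universal covering $\varpi\colon\widetilde{\mathcal N}\to\mathcal N$ is compact and satisfies (A). We embed $\widetilde{\mathcal N}$ isometrically into a Euclidean space.

**Step 1. Local operators.** The sphere $\mathbb S^{m-1}$ is simply connected and $2\le p-1<m-1$. By [18, Theorem 1], every $u\in W^{1-1/p,p}(\mathbb S^{m-1},\mathcal N)$ has a lifting $\tilde u\in W^{1-1/p,p}(\mathbb S^{m-1},\widetilde{\mathcal N})$. It is unique up to deck transformations [3, 18].

On any cube, the Gagliardo energy of such a lifting is at most a constant times that of $u$, with a constant independent of the cube. This is the one-dimensional estimate of [18, §3.2] applied on almost every coordinate line, as in [18, §3.3]. Covering the sphere by small cubes in charts, we obtain for small $t>0$
$$
\iint_{|x-y|<t}\frac{|\tilde u(x)-\tilde u(y)|^p}{|x-y|^{m+p-2}}\,dx\,dy\le C\iint_{|x-y|<Ct}\frac{|u(x)-u(y)|^p}{|x-y|^{m+p-2}}\,dx\,dy. \tag{3.2}
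$$

Let $u_n\to u$. By (3.2), the liftings $\tilde u_n$ are bounded in $W^{1-1/p,p}$, so a subsequence converges almost everywhere to a lifting of $u$. The convergence is strong, since (3.2) is uniformly small for small $t$ and dominated convergence applies away from the diagonal. After a deck transformation, the limit is any prescribed lifting of $u$.

Distinct liftings of the same map are at $L^1$ distance at least $2\eta$, for some fixed $\eta>0$. Given $u_0$ and a lifting $\tilde u_0$, let $\mathcal O$ be the set of maps $u$ that have a lifting $\tilde u$ with $\|\tilde u-\tilde u_0\|_{L^1}<\eta$. This lifting is unique. By the previous paragraph, $\mathcal O$ is open and $u\mapsto\tilde u$ is continuous on $\mathcal O$. Extending $\tilde u$ by Proposition 3.1 and composing with $\varpi$, we get a continuous right inverse of the trace on the neighborhood $\mathcal O$ of $u_0$.

**Step 2. Gluing.** The trace space is a separable metric space. It therefore has a locally finite partition of unity $(\theta_i)_{i\in\mathbb N}$ such that $\operatorname{supp}\theta_i$ lies in an open set $\mathcal O_i$ carrying a continuous right inverse $\operatorname{Ext}_i$. We set $\sigma_i=1-\theta_i/\max_l\theta_l$.

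Given $u$, let $i_1<\dots<i_n$ be the indices such that $u\in\operatorname{supp}\theta_i$. We define
$$
U_0=\operatorname{Ext}_{i_1}u,\qquad U_l=(\operatorname{Ext}_{i_l}u)\star_{\sigma_{i_l}(u)}U_{l-1}\quad(1\le l\le n),\qquad\operatorname{Ext}u=U_n .
$$
One of the numbers $\sigma_{i_l}(u)$ vanishes, so $U_n$ is unchanged if $U_0$ is replaced by another extension of $u$. It is also unchanged if we insert further indices $i$ with $u\in\mathcal O_i$ and $\sigma_i(u)=1$. Near any given map, $\operatorname{Ext}$ can therefore be computed from one fixed list of indices, and it is continuous by Lemma 3.4. ∎

### 3.3. Characterization of the targets

*Proof of Theorem 1.1.* Condition (B) is sufficient by Proposition 3.3.

Conversely, assume that there is a continuous extension operator. The trace is then surjective, so (C) holds by [22]. If (B) failed, Theorem 1.3 would apply with $j\ge2$, and the operator would be unbounded on a compact set. This contradicts its continuity. ∎

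*Proof of Theorem 1.2.* The third statement implies the first by Proposition 3.1, and the first implies the second.

If the second holds, then (C) holds by [22]. Assume that (A) fails, and apply Proposition 2.1 with $\tau=1$ and $U_z=\operatorname{Ext}u_z$. For all $k\ge k_0$ we obtain
$$
c\,k^{\frac{p-j+1}{m-j+1}}\le C\bigl(1+k^{\frac{p-j}{m-j}}\bigr).
$$
This is impossible for large $k$, since $p<m$. ∎
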